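\documentclass{article}

\usepackage{geometry}
\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pairs}{\mathrm{Pairs}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Bot}{\mathrm{Bot}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Thr}{\mathrm{Thr}}
\newcommand{\rest}{{\restriction}}

\newcommand\blfootnote[1]{%
  \begingroup
  \renewcommand\thefootnote{}\footnote{#1}%
  \addtocounter{footnote}{-1}%
  \endgroup
}

\title{Cardinality quantifiers in logics with interpolation}
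\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is shown that a logic with Craig's interpolation property can go beyond first-order logic only by counting. Every regular logic with many-sorted interpolation that properly extends first-order logic on finite vocabularies contains the quantifier ``there are at least $\kappa$ many'', for some infinite cardinal $\kappa$. If the least such $\kappa$ is uncountable, then each sentence of the logic agrees with a first-order sentence on all structures of size less than $\kappa$. No compactness, L\"owenheim-Skolem or definability hypothesis is imposed, and a corresponding result holds for one-sorted interpolation.

Three consequences: (i) A countably compact or axiomatizable logic with interpolation is first-order on countable structures. (ii) There is a compact logic that has no countably compact extension with interpolation. (iii) First-order logic is characterized by many-sorted interpolation together with the upward L\"owenheim-Skolem property. The proofs rest on a back-and-forth construction along a cut in a non-standard model of arithmetic of arbitrary cardinality.
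\end{abstract}

\section{Introduction}

\blfootnote{{\bf MSC 2020:} 03C95, 03C40 (primary), 03C80, 03C62, 03H15 (secondary)}
\blfootnote{{\bf Keywords:} Abstract logic, Interpolation, Cardinality quantifier, Lindstr\"om theorem, Nonstandard model, Cut, Back-and-forth}

In \cite{Lin69} Lindstr\"om proved that first-order logic has no proper extension which combines the downward L\"owenheim-Skolem property with countable compactness, or with the upward L\"owenheim-Skolem property. Interpolation has been much harder to place. Friedman asked whether it characterizes first-order logic among the compact logics \cite{Fri75}, and Feferman asked whether the logic with the quantifier ``there are uncountably many'' has a countably compact extension with interpolation (see \cite{HS91}). We refer to \cite{BF85} for the classical theory and to \cite{Vaa25} for a recent survey.

On the negative side, Caicedo showed that interpolation fails in all proper extensions of first-order logic by quantifiers from a wide class, which includes those of monadic type \cite{Cai90}. Mundici showed that for certain logics satisfying a form of Robinson's consistency theorem, equivalence of countable structures is just elementary equivalence; he assumed a bound on the number of quantifiers, as well as forms of compactness and of the L\"owenheim-Skolem property \cite{Mun81}. On the positive side, interpolation holds in $\LL_{\omega_1\omega}$ \cite{Lop65} and in Shelah's infinitary logic \cite{She12}. Moreover, from two strongly compact cardinals, Hodges and Shelah obtained a countably compact proper extension of first-order logic with interpolation \cite{HS91}.

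These examples have one thing in common. Each of them can say ``there are at least $\kappa$ many'', for some infinite $\kappa$. This paper shows that no example can avoid doing so.

Some terminology is needed to state the result (the details are in Section \ref{logics}). A class of cardinals is {\em projective} in a logic $\LL$ if it consists of the sizes that a unary predicate takes in the models of some $\LL$-sentence. $\LL$ {\em recognizes} a cardinal $\kappa$ if the class of cardinals below $\kappa$ and its complement are both projective. $\LL$ {\em defines} $\kappa$ if some sentence in the empty vocabulary holds in exactly the sets of size at least $\kappa$. Under many-sorted interpolation the two notions coincide. $\LL$ is {\em first-order on} a class of structures if each of its sentences agrees on that class with a first-order sentence.

Theorem \ref{main} states that a logic with interpolation either recognizes an infinite cardinal $\kappa \leq \lambda$, or is first-order on the structures of size at most $\lambda$. Here $\lambda$ is any infinite cardinal, and only the usual closure properties are required of the logic. So under many-sorted interpolation, the first infinite size at which a logic departs from first-order logic can be read off from what it says about pure sets (Corollary \ref{threshold cor}).

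Corollary \ref{countable cor} shows that a logic with interpolation is first-order on countable structures as soon as it is countably compact or axiomatizable. This is a strong form of Mundici's conclusion, obtained without any assumption about quantifiers or small models. It is in contrast with Shelah's discovery that a compact logic can be stronger than first-order logic on countable structures \cite{She75}. We deduce in Corollary \ref{fields cor} that the compact logic of Mekler and Shelah for ordered fields \cite{MS93} has no countably compact extension with interpolation. Thus the analogue of Feferman's question for that logic has a negative answer in $\mathrm{ZFC}$. Feferman's original question is not decided here.

Finally, Corollary \ref{char cor} gives several characterizations of first-order logic. It is the only logic with interpolation that is first-order on structures with one unary predicate, and the only logic with many-sorted interpolation and the upward L\"owenheim-Skolem property. A compact logic recognizes no infinite cardinal, so the case asked about by Friedman is also covered.

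\section{Motivation}

The idea of Lindstr\"om's proof, which we shall also use, is to describe a winning strategy for a finite Ehrenfeucht-Fra\"iss\'e game by a sentence, and to pass to a model in which the game has non-standard length. If that model is countable, then the first player can enumerate both structures during the standard rounds, and the strategy produces an isomorphism. In an uncountable model there need not be any such enumeration.

Interpolation allows us to divide the task between two sentences. One of them describes the strategy. The other describes an external play, which we call a {\em thread}, in which every move is eventually made. The two sentences share only the space of plays $Y^l$, where $Y$ is the set of moves, with the relations of agreement at each coordinate. The shared vocabulary has no means of comparing moves made in different rounds.

A strategy requires $Y$ to be as large as the structures. On the other hand, it is shown in Sections \ref{chains} and \ref{threads} that if $Y$ is finite and $l$ is a suitable non-standard number, then a thread always exists. So an interpolant must distinguish a power of an infinite set from a power of a finite set. If we shrink the factors one at a time, as in the hybrid arguments of complexity theory, then its truth value changes at a step where only the size of one pure set has changed. This is where counting enters. In Section \ref{two-cardinal}, further applications of interpolation extract a single cardinal from that phenomenon.

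\section{Abstract logics and projective classes}\label{logics}

The meta-theory is $\mathrm{ZFC}$. A {\em vocabulary} is a finite set of constant symbols and relation symbols of positive arity; functions are represented by their graphs. Structures are one-sorted and non-empty.

An {\em interpretation} $\Gamma$ of a vocabulary $\tau$ in a vocabulary $\tau'$ consists of first-order $\tau'$-formulae: one with a single free variable for the domain, and one for each symbol of $\tau$. For a $\tau'$-structure $\M$, these formulae determine a $\tau$-structure $\Gamma(\M)$, provided that the domain is non-empty and that the formula for each constant defines a single element of the domain.

\begin{dfn}
A {\em logic} $\LL$ assigns to each vocabulary $\tau$ a class $\LL[\tau]$ of sentences, with a satisfaction relation between $\tau$-structures and these sentences, such that:
\begin{enumerate}[(L1)]
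\item Isomorphic structures satisfy the same sentences.
\item $\LL[\tau]$ includes the first-order $\tau$-sentences and is closed under $\neg$ and $\wedge$.
\item If $\phi \in \LL[\tau]$ and $c \in \tau$ is a constant, then there is a sentence $\exists c . \phi \in \LL[\tau \setminus \{c\}]$ with the usual meaning.
\item If $\phi \in \LL[\tau]$ and $\Gamma$ interprets $\tau$ in $\tau'$, then there is $\phi^\Gamma \in \LL[\tau']$, which holds in $\M$ iff $\Gamma(\M)$ is defined and satisfies $\phi$.
\end{enumerate}
$\LL$ is {\em first-order} if each of its sentences is equivalent to a first-order sentence.
\end{dfn}

Special cases of (L4) are enlarging the vocabulary, renaming symbols, and forming the relativization $\phi^P$ to a unary predicate $P$. Every regular logic in the sense of \cite[Chapter II]{BF85} satisfies (L1)--(L4) on our vocabularies.

\begin{dfn}
$\LL$ has {\em interpolation} if whenever $\phi \in \LL[\tau]$, $\psi \in \LL[\tau']$ and $\phi \models \psi$, there is $\theta \in \LL[\tau \cap \tau']$ such that $\phi \models \theta$ and $\theta \models \psi$.

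A class of $\tau$-structures is a {\em relativized projective class} if, for some sentence $\phi$ in a vocabulary including $\tau$ and a new unary predicate $U$, it consists of the $\tau$-structures induced on $U$ by the models of $\phi$. $\LL$ has {\em many-sorted interpolation} if any two disjoint relativized projective classes of $\tau$-structures are separated by a sentence of $\LL[\tau]$.
\end{dfn}

The latter is the one-sorted formulation of Craig's theorem for many-sorted vocabularies. It implies interpolation, as is seen by letting $U$ be the whole domain.

For a sentence $\psi$ whose vocabulary contains the unary predicate $U$, let
\[
\Sp(\psi, U) = \{ |U^\M| \mid \M \models \psi \}.
\]
The classes of cardinals of this form are the {\em projective} ones. Recall that $\LL$ {\em recognizes} $\kappa$ if $\{\mu \mid \mu < \kappa\}$ and $\{\mu \mid \mu \geq \kappa\}$ are projective. If $\LL$ has many-sorted interpolation, then it defines every infinite cardinal that it recognizes; the converse is trivial. A regular logic that defines $\kappa$ contains the quantifier ``there are at least $\kappa$ many'', by relativization.

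The following observation takes the place of compactness in our arguments.

\begin{lemma}[Overspill]\label{overspill}
Suppose that $\LL$ does not recognize $\aleph_0$. If $\Sp(\psi, U)$ contains arbitrarily large finite cardinals, then it contains an infinite cardinal.
\end{lemma}
\begin{proof}
Otherwise $\Sp(\psi \wedge U' \subseteq U, U')$ is the class of finite cardinals, where $U'$ is new. The class of infinite cardinals is projective already in first-order logic. So $\LL$ would recognize $\aleph_0$.
\end{proof}

$\LL$ is {\em (countably) compact} if every finitely satisfiable (countable) set of sentences is satisfiable; the sentences may have different vocabularies. We call $\LL$ {\em weakly axiomatizable} if for each $\psi \in \LL[\tau]$, the set of first-order $\tau$-sentences that follow from $\psi$ is recursively enumerable. Any logic with an effective syntax and a recursively enumerable set of validities has this property.

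\begin{prop}\label{not recognize}
Let $\LL$ be a logic.
\begin{enumerate}[{\normalfont (a)}]
\item If $\LL$ is countably compact or weakly axiomatizable, then it does not recognize $\aleph_0$.
\item If $\LL$ is compact, then it recognizes no infinite cardinal.
\end{enumerate}
\end{prop}
\begin{proof}
The claims about compactness follow by adding constants for distinct elements of $U$. Now suppose that $\Sp(\psi, U)$ is the class of finite cardinals. Let $\chi$ range over the first-order sentences in one new binary predicate. Then $\psi \wedge \exists x . U(x) \models \chi^U$ iff $\chi$ holds in all finite structures. By Trakhtenbrot's theorem, the set of such $\chi$ is not recursively enumerable.
\end{proof}

\section{Chains in non-standard models of arithmetic}\label{chains}

We work with the fragment $\mathrm{I}\Sigma_1$ of arithmetic, because it is finitely axiomatizable and proves induction for primitive recursive predicates \cite[Chapter I]{HP93}. A set, function or sequence is {\em internal} to a model $\N \models \mathrm{I}\Sigma_1$ if it is coded by an element of $\N$ as a finite object. All the conditions that we use to define internal sets, or to choose greatest elements, are primitive recursive in their parameters. The length of a sequence $s$ is denoted $|s|$.

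Let $W_n$ be a finite initial segment of the natural numbers, primitive recursive in $n$, which contains all numbers below $n$, the codes of all sequences in $n^{<n}$, and the codes of all subsets of $n^{<n}$. Let $T_n$ be the tree of sequences over $W_n$ of length at most $n$, ordered by extension. For $n \in \N$ these objects are evaluated in $\N$. A {\em chain} in $T_n$ is a non-empty set of pairwise comparable nodes, which need not be internal.

The next lemma is a special case of the analysis of cuts and trees by Malliaris and Shelah \cite{MS16}. We include a direct proof, in which the two cases are adapted from their treatment of symmetric and asymmetric cuts.

\begin{lemma}[Malliaris-Shelah-style]\label{chain lemma}
Let $\N \models \mathrm{I}\Sigma_1$ be of any cardinality and let $n \in \N$ be non-standard. Then $T_n$ has a chain with no upper bound.
\end{lemma}
\begin{proof}
Suppose not. Then for every chain there is a node of length $n$ that extends all its members.

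Write $W = W_n$. Let $\pp$ be the least cardinality of a family of internal subsets of $W$ that has the finite intersection property and empty intersection. The complements of singletons form such a family, so $\pp$ exists, and it is infinite. We refer to the minimality of $\pp$ as {\em saturation}.

Fix a strictly increasing sequence $(b_\alpha)_{\alpha < \pp}$ with $b_0 = 0$, such that $b_\alpha < n - k$ for all $\alpha < \pp$ and all standard $k$. If $\pp = \aleph_0$, take $b_\alpha = \alpha$. Otherwise, for $\alpha > 0$, choose $b_\alpha$ by saturation in all the intervals $(b_\beta, n-k)$, where $\beta < \alpha$ and $k$ is standard. Put
\[
S = \{ i \mid \exists \alpha < \pp . \, i < b_\alpha \}, \qquad J = \{ i < n \mid i \notin S \}.
\]
$S$ is a non-empty initial segment closed under successor. So $J$, which contains $n-1$, has no least element.

\medskip
{\em Claim.} Let $(Q_i)_{i<n}$ be an internal $\subseteq$-decreasing sequence of subsets of $W$, and let $P_\alpha \subseteq W$ be internal for each $\alpha < \pp$. Suppose that $\{ Q_{b_\alpha}, P_\alpha \mid \alpha < \pp \}$ has the finite intersection property. Then there are a node $s$ of length $n$ and elements $c_\alpha \in J$, such that $s_i \in Q_i \cap P_\alpha$ whenever $\alpha < \pp$ and $b_\alpha \leq i \leq c_\alpha$.

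\medskip
To prove the claim, we construct an increasing sequence of nodes $s^\alpha$ of length $b_\alpha$, such that
\[
s^\alpha_i \in Q_i \cap P_\beta, \text{ whenever } \beta < \alpha \text{ and } b_\beta \leq i < b_\alpha. \tag{$\dagger$}
\]
Let $s^0$ be empty. Given $0 < \alpha < \pp$, let $u$ be a node of length $n$ extending all the earlier $s^\gamma$. For each $\beta < \alpha$, let $d_\beta$ be the greatest $d \in [b_\beta, b_\alpha]$ such that $u_i \in Q_i \cap P_\beta$ for all $i \in [b_\beta, d)$. By ($\dagger$) for the earlier nodes, $b_\gamma \leq d_\beta$ for all $\beta, \gamma < \alpha$. So by saturation there is $d$ lying in every interval $[b_\beta, d_\beta]$ with $\beta < \alpha$. By saturation again, there is $w \in Q_{b_\alpha} \cap \bigcup_{\gamma \leq \alpha}\bigcap_{\beta<\alpha} P_\beta$, that is, an element of $Q_{b_\alpha}$ belonging to every $P_\beta$ with $\beta < \alpha$. Let $s^\alpha$ be $u \rest d$ followed by copies of $w$ up to length $b_\alpha$. This node extends the earlier ones and satisfies ($\dagger$).

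Now let $s$ be a node of length $n$ extending every $s^\alpha$. Then $s_i \in Q_i \cap P_\alpha$ whenever $b_\alpha \leq i \in S$. Let $c_\alpha$ be the greatest $c < n$ such that this holds for all $i \in [b_\alpha, c]$. Since $S$ has no greatest element, $c_\alpha \in J$. The claim is proved.

\medskip
First apply the claim with $Q_i = W$ and with a family $\{P_\alpha \mid \alpha < \pp\}$ as in the definition of $\pp$. For each $i \in J$ there is $\alpha$ such that $s_i \notin P_\alpha$, whence $c_\alpha < i$. So the downward cofinality $\rho$ of $J$ is an infinite cardinal with $\rho \leq \pp$. Let $(a_\xi)_{\xi < \rho}$ be strictly decreasing and downwards cofinal in $J$.

{\em Case 1: $\rho = \pp$.} We construct an increasing sequence of nodes $t^\alpha$, for $\alpha < \pp$, such that $t^\alpha$ is a non-increasing sequence of numbers, of length $b_\alpha + 1$, with last entry $a_\alpha$. Let $t^0 = (a_0)$. Given $\alpha > 0$, take an upper bound of the earlier nodes. Pass to its longest initial segment of length at most $b_\alpha$ that is non-increasing and has all entries $\geq a_\alpha$. This segment still extends the earlier nodes. Pad it with copies of $a_\alpha$ to obtain $t^\alpha$.

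Let $t$ be a node of length $n$ extending every $t^\alpha$, and let $c < n$ be greatest such that $t_0 \geq \dots \geq t_c \geq c$. Each $b_\alpha$ satisfies this condition, so
\[
b_\alpha \leq c \leq t_c \leq t_{b_\alpha} = a_\alpha
\]
for all $\alpha < \pp$. Thus $c$ is a least element of $J$, a contradiction.

{\em Case 2: $\rho < \pp$.} For each $\gamma < \rho^+$, fix an injection $g_\gamma : \gamma \rightarrow \rho$. Since $|\gamma| < \pp$, saturation provides an internal sequence $r_\gamma \in n^{<n}$ of length $b_\gamma$, such that
\[
r_\gamma(b_\beta) = a_{g_\gamma(\beta)}, \text{ for all } \beta < \gamma.
\]
Let $Q_i$ consist of the codes of those $D \subseteq n^{<n}$ such that $r'(|r|) \geq i$ whenever $r, r' \in D$ and $|r| < |r'|$. For $\gamma < \rho^+$, let $P_\gamma$ consist of the codes of those $D \subseteq n^{<n}$ that contain $r_\gamma$. For $\rho^+ \leq \gamma < \pp$, let $P_\gamma = W$. Any set of finitely many $r_\gamma$ belongs to every $Q_{b_\alpha}$, so the claim applies. Let $s$ and $(c_\gamma)_{\gamma < \pp}$ be as it provides.

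For each $\gamma < \rho^+$ there is $\xi < \rho$ with $a_\xi \leq c_\gamma$. So one $\xi$ works for all $\gamma$ in a set $H \subseteq \rho^+$ of size $\rho^+$. Choose $\gamma \in H$ such that $|H \cap \gamma| = \rho$. Since $g_\gamma$ is injective, there is $\beta \in H \cap \gamma$ with $g_\gamma(\beta) > \xi$. The set coded by $s_{a_\xi}$ belongs to $Q_{a_\xi}$ and contains both $r_\beta$ and $r_\gamma$. Hence
\[
a_{g_\gamma(\beta)} = r_\gamma(|r_\beta|) \geq a_\xi,
\]
contradicting that $(a_\xi)_{\xi<\rho}$ is strictly decreasing.
\end{proof}

\section{Threads through products}\label{threads}

Let $\sigma = \{I, <, E\}$, where $I$ is unary, $<$ is binary and $E$ is ternary. In a $\sigma$-structure, the elements of $I$ are called {\em indices} and the other elements are called {\em points}.

Given a non-empty finite linear order $(I, <)$ and non-empty sets $(Y_i)_{i \in I}$, their {\em product structure} has the elements of $I$ as indices and the elements of $\prod_{i \in I} Y_i$ as points, with
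\[
E(i, x, y) \Leftrightarrow x(i) = y(i).
\]
If there are $l$ indices and every factor is the cardinal $\mu$, then this structure is denoted $\Pi(\mu, l)$.

\begin{dfn}
A {\em thread} in a $\sigma$-structure is a set $G$ of pairs $(i, x)$, where $i$ is an index and $x$ is a point, such that:
\begin{enumerate}[(T1)]
\item If $(i, x), (j, y) \in G$ and $i \leq j$, then $E(k, x, y)$ for all indices $k \leq i$.
\item For every point $z$, there is $(i, x) \in G$ such that $E(i, x, z)$.
\end{enumerate}
$\Thr$ is the first-order sentence in $\sigma \cup \{G\}$ saying that $G$ is a thread.
\end{dfn}

Thus a thread describes a function on an initial segment of the indices, which follows some point up to each index in its domain, and which meets every point somewhere. Condition (T2) is reminiscent of the infinitely equal reals of set theory.

\begin{constr}\label{constr Gamma}
Fix a standard $m \geq 2$. For each $n$, let $I_n$ be the set of pairs $(j, h)$ such that $j \leq n$ and $h : T_n \rightarrow m$. Order $I_n$ first by $j$ and then by the code of $h$. The product structure over $I_n$ with all factors equal to $m$ is coded primitive recursively in $n$. This gives an interpretation $\Gamma_m$ of $\sigma$ in the vocabulary of arithmetic with a constant for $n$. In the standard model,
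\[
\Gamma_m(\mathbb{N}, n) \cong \Pi(m, |I_n|).
\]
For any $\N \models \mathrm{I}\Sigma_1$, the points of $\Gamma_m(\N, n)$ are the internal functions from $I_n$ to $m$.
\end{constr}

The next proof ends with a version of the familiar observation that the branches of a tree of bounded width are isolated.

\begin{thm}\label{thread thm}
If $\N \models \mathrm{I}\Sigma_1$ and $n \in \N$ is non-standard, then $\Gamma_m(\N, n)$ has a thread.
\end{thm}
\begin{proof}
By Lemma \ref{chain lemma}, let $C$ be a chain in $T_n$ with no upper bound. For $t \in T_n$, define a point $x_t$ by putting $x_t(j, h) = h(t \rest j)$ if $j \leq |t|$, and $x_t(j, h) = 0$ otherwise. Let
\[
G = \{ ((j, h), x_t) \mid t \in C \wedge (j, h) \in I_n \wedge j \leq |t| \}.
\]
Since $C$ is a chain, (T1) holds. Suppose that a point $z$ is a counterexample to (T2), and put
\[
T' = \{ s \in T_n \mid z(j, h) \neq h(s \rest j), \text{ for all } (j, h) \in I_n \text{ with } j \leq |s| \}.
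\]
Then $T'$ is internal, is closed under initial segments, and includes $C$.

$T'$ does not have $m$ distinct nodes of the same length $j$. Indeed, there would be an internal $h$ mapping those nodes onto $m$, and then $z(j, h) = h(s)$ for one of them.

Pick $t_0 \in C$. Given $t_r \in C$, where $r < m$, let $s_r$ be a node of maximal length among the extensions of $t_r$ in $T'$. Since $s_r$ is not an upper bound of $C$, we may pick $t_{r+1} \in C$ which is not an initial segment of $s_r$. Note that $t_{r+1}$ extends $t_r$. Put $j = |t_m|$. By maximality, $|s_r| \geq j$ for all $r < m$. If $r < r' < m$, then $s_{r'} \rest j$ extends $t_{r+1}$, whereas $s_r \rest j$ does not. So the nodes $s_r \rest j$, for $r < m$, are $m$ distinct nodes of $T'$ of length $j$. This is a contradiction.
\end{proof}

\begin{cor}\label{finite cor}
Suppose that $\LL$ does not recognize $\aleph_0$, and that $\theta \in \LL[\sigma]$ satisfies $\theta \models \neg \Thr$. Then for every finite $m \geq 2$, there is a finite $l \geq 1$ such that $\Pi(m, l) \models \neg\theta$.
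\end{cor}
\begin{proof}
Suppose that this fails for $m$. Let $\psi$ be the conjunction of $\mathrm{I}\Sigma_1$, $\theta^{\Gamma_m}$ and $\forall x . (U(x) \leftrightarrow x < n)$. Then $(\mathbb{N}, n)$ expands to a model of $\psi$ for every $n \geq 1$. By Lemma \ref{overspill}, $\psi$ has a model in which $n$ is non-standard. So by Theorem \ref{thread thm}, some model of $\theta$ has a thread, contrary to assumption.
\end{proof}

We now turn to the sentence that describes a strategy.

\begin{constr}
Let $\tau$ be relational and let $\phi \in \LL[\tau]$. Add to $\sigma$ two unary predicates $A$ and $B$, two disjoint copies of $\tau$, and a $4$-ary predicate $R$, all distinct from $G$. The two copies of $\tau$ induce $\tau$-structures $\mathcal{A}$ on $A$ and $\mathcal{B}$ on $B$. Let $\Str_\phi$ be the $\LL$-sentence expressing the following:
\begin{enumerate}[(S1)]
\item The indices are linearly ordered by $<$, $\mathcal{A} \models \phi$ and $\mathcal{B} \models \neg\phi$.
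\item If $R(i, x, a, b)$, then $i$ is an index, $x$ is a point, $a \in A$ and $b \in B$. Moreover, $R(i, y, a, b)$ then holds for every point $y$ such that $E(k, x, y)$ for all indices $k \leq i$.
\item For each point $x$, the set $f_x = \{ (a, b) \mid \exists i . R(i, x, a, b) \}$ is a partial isomorphism from $\mathcal{A}$ to $\mathcal{B}$.
\item For each $a \in A$, there is a point $z$ such that $E(i, x, z) \rightarrow \exists b . R(i, x, a, b)$, for all indices $i$ and points $x$. For each $b \in B$, there is a point $z$ such that $E(i, x, z) \rightarrow \exists a . R(i, x, a, b)$, for all indices $i$ and points $x$.
\end{enumerate}
Note that (S3) is first-order, because $\tau$ is finite.
\end{constr}

\begin{lemma}\label{strategy lemma}
Let $\tau$ be relational, let $\phi \in \LL[\tau]$ and let $\lambda$ be an infinite cardinal.
\begin{enumerate}[{\normalfont (a)}]
\item $\Str_\phi \models \neg \Thr$.
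\item If $\phi$ agrees with no first-order sentence on the structures of size at most $\lambda$, then $\Pi(\lambda, l)$ expands to a model of $\Str_\phi$, for every finite $l \geq 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that a model of $\Str_\phi$ has a thread $G$, and put
\[
f = \{ (a, b) \mid \exists (i, x) \in G . R(i, x, a, b) \}.
\]
Given finitely many pairs in $f$, choose witnesses in $G$ for them, and let $(j, y)$ be one of these witnesses with greatest index. By (T1) and (S2), all the given pairs belong to $f_y$. So by (S3), $f$ is a partial isomorphism. By (T2) and (S4), it has domain $A$ and image $B$. Hence $\mathcal{A} \cong \mathcal{B}$, contradicting (S1).

(b) Agreement on first-order sentences of quantifier rank at most $l$ has finitely many equivalence classes, each of which is first-order definable. So one class contains structures $\mathcal{A} \models \phi$ and $\mathcal{B} \models \neg\phi$, both of size at most $\lambda$. Fix a winning strategy for the second player in the Ehrenfeucht-Fra\"iss\'e game of length $l$ on these structures.

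Since $\Pi(\lambda, l)$ has size $\lambda$, we may assume that $A$ and $B$ are disjoint subsets of its domain. Fix a surjection $e : \lambda \rightarrow A \cup B$. Each point $x$ determines a play, in which the first player chooses $e(x(i))$ in round $i$ and the second player follows the strategy. Let $R(i, x, a, b)$ hold iff $(a, b) \in A \times B$ is the pair chosen in round $i$ of this play. Then (S1) and (S2) are clear, and (S3) holds because the strategy is winning. The constant functions witness (S4).
\end{proof}

\section{Two-cardinal sentences}\label{two-cardinal}

\begin{dfn}
A {\em two-cardinal sentence} is an $\LL$-sentence $\psi$ with unary predicates $U$ and $V$, such that $|U^\M| < |V^\M|$ for every $\M \models \psi$. We write
\[
\Pairs(\psi) = \{ (|U^\M|, |V^\M|) \mid \M \models \psi \}.
\]
A {\em $\psi$-ladder} of length $k$, where $1 \leq k < \omega$, is a sequence $(\mu_1, \nu_1), \dots, (\mu_k, \nu_k)$ in $\Pairs(\psi)$ such that $\nu_i \leq \mu_{i+1}$ for $1 \leq i < k$. $\Bot_k(\psi)$ is the class of cardinals that are $\leq \mu_1$ for some such ladder, and $\Top_k(\psi)$ is the class of cardinals that are $\geq \nu_k$ for some such ladder.
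\end{dfn}

$\Bot_k(\psi)$ and $\Top_k(\psi)$ are projective: Take $k$ renamed and relativized copies of $\psi$, and add injections witnessing the required inequalities.

\begin{lemma}\label{hybrid lemma}
For every $\theta \in \LL[\sigma]$ there is a two-cardinal sentence $\psi$ with the following property: If $1 \leq \mu < \lambda$, and $\theta$ has different truth values in $\Pi(\mu, l)$ and $\Pi(\lambda, l)$ for some finite $l \geq 1$, then $(\mu, \lambda) \in \Pairs(\psi)$.
\end{lemma}
\begin{proof}
Let $\psi \in \LL[\sigma \cup \{c, U, V\}]$ express the following:
\begin{enumerate}[(i)]
\item $c$ is an index, $<$ only relates indices, and $E(i, x, y)$ only holds when $i$ is an index and $x, y$ are points. For each index $i$, $E(i, \cdot, \cdot)$ is an equivalence relation $E_i$ on the points.
\item For all points $x$ and $y$, there is exactly one point that is $E_c$-equivalent to $y$ and $E_i$-equivalent to $x$ for every index $i \neq c$. We denote it $x[y]$.
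\item $V$ is a set of representatives for the $E_c$-classes, and $U \subseteq V$.
\item $\theta$ has different truth values in the whole $\sigma$-structure, and in the substructure that consists of the indices and of the points that are $E_c$-equivalent to a member of $U$.
\end{enumerate}
Consider a model of $\psi$, and suppose that there is a bijection $h : V \rightarrow U$. For each point $x$, let $v(x) \in V$ represent its $E_c$-class. The map that fixes the indices and sends each point $x$ to $x[h(v(x))]$ is an isomorphism from the whole $\sigma$-structure onto the substructure in (iv); by the uniqueness in (ii), its inverse sends $x$ to $x[h^{-1}(v(x))]$. This contradicts (iv). So $\psi$ is a two-cardinal sentence.

Now let $\mu$, $\lambda$ and $l$ be as in the statement. Pass from $\Pi(\lambda, l)$ to $\Pi(\mu, l)$ by shrinking one factor at a time from $\lambda$ to $\mu$. The truth value of $\theta$ changes at some step, say at the index $c$. The structure just before that step expands to a model of $\psi$ with $|U| = \mu$ and $|V| = \lambda$.
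\end{proof}

\begin{lemma}\label{ladder lemma}
If $\LL$ does not recognize $\aleph_0$ and $\psi$ is a two-cardinal sentence, then there is a finite bound on the lengths of $\psi$-ladders.
\end{lemma}
\begin{proof}
A family $(\M_j)_{j \in K}$ of structures can be coded in a single structure, using an extra argument $j$ for the domain and for each symbol. By (L3) and (L4), there is an $\LL$-sentence expressing the following about such a family:
\begin{enumerate}[(i)]
\item $K$ is linearly ordered with a greatest element, and every element that is not least has an immediate predecessor.
\item $\M_j \models \psi$, for all $j \in K$.
\item For all $i < j$ in $K$, $F(i, j, \cdot, \cdot)$ is an injection of $V^{\M_i}$ into $U^{\M_j}$.
\end{enumerate}
A ladder of length $k$ yields a model with $|K| = k$. So if there is no bound, then by Lemma \ref{overspill} there is a model with $K$ infinite. By (i), $K$ then has an infinite descending sequence $j_0 > j_1 > \cdots$. By (ii) and (iii), the cardinals $|U^{\M_{j_r}}|$ are strictly decreasing in $r$, which is impossible.
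\end{proof}

For $\chi \in \LL[\{U\}]$ and cardinals $\mu \geq 0$ and $\eta \geq 1$, let $\chi(\mu, \eta)$ be the truth value of $\chi$ in a structure where $U$ has size $\mu$ and its complement has size $\eta$. The parameter $\eta$ is needed because one-sorted interpolation does not allow the domain to grow.

\begin{lemma}\label{separation lemma}
Suppose that $\LL$ has interpolation. Let $X$ and $Y$ be non-empty projective classes of cardinals, such that every member of $X$ is below $\min Y$.
\begin{enumerate}[{\normalfont (a)}]
\item There are $\chi \in \LL[\{U\}]$ and an infinite $\eta_0$, such that $\chi(\mu, \eta_0)$ is true for all $\mu \in X$ and false for $\mu = \min Y$.
\item If $\LL$ does not recognize $\aleph_0$, then it recognizes a cardinal $\kappa \leq \min Y$ that is above every member of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $X = \Sp(\delta, U)$ and $Y = \Sp(\varepsilon, U)$, where the vocabularies of $\delta$ and $\varepsilon$ share only $U$. Let $P$ and $P'$ be new unary predicates. Since $X$ and $Y$ are disjoint,
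\[
\delta^P \wedge U \subseteq P \models \neg (\varepsilon^{P'} \wedge U \subseteq P').
\]
Let $\chi$ be an interpolant. Note that $X$ is a set. For each $\mu \in X$ choose a model of $\delta$ with $|U| = \mu$, and choose a model of $\varepsilon$ with $|U| = \min Y$. Any infinite $\eta_0$ bounding the sizes of these models is as required.

(b) Say that a cardinal $\kappa > 0$ is a {\em change point} if there is $\eta \geq 1$ such that
\[
\forall \mu < \kappa . \exists \mu' . \big( \mu \leq \mu' < \kappa \wedge \chi(\mu', \eta) \neq \chi(\kappa, \eta) \big).
\]
Let $\kappa$ be the least cardinal above all members of $X$ such that $\chi(\kappa, \eta_0)$ is false. Then $\kappa \leq \min Y$. Each $\mu < \kappa$ is either bounded by a member of $X$, or itself makes $\chi(\mu, \eta_0)$ true. So $\kappa$ is a change point, and it suffices to show that $\LL$ recognizes every change point.

Let $\psi$ say that $U \subseteq V$, that $Z$ is non-empty and disjoint from $V$, and that $\chi$ has different truth values in the structures $(U \cup Z, U)$ and $(V \cup Z, V)$. This is a two-cardinal sentence, and
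\[
\Pairs(\psi) = \{ (\mu, \nu) \mid \mu < \nu \wedge \exists \eta \geq 1 . \chi(\mu, \eta) \neq \chi(\nu, \eta) \}.
\]
If $(\mu, \nu) \in \Pairs(\psi)$, as witnessed by $\eta$, then the least $\nu' > \mu$ with $\chi(\nu', \eta) \neq \chi(\mu, \eta)$ is a change point in $(\mu, \nu]$. Conversely, if $\nu$ is a change point and $\mu < \nu$, then $(\mu', \nu) \in \Pairs(\psi)$ for some $\mu' \geq \mu$. It follows that an interval $(\mu, \nu]$ contains at least $j$ change points iff there is a $\psi$-ladder of length $j$ with $\mu \leq \mu_1$ and $\nu_j \leq \nu$.

So by Lemma \ref{ladder lemma}, there are only finitely many change points, say $\kappa_1 < \dots < \kappa_k$. Moreover,
\[
\{ \nu \mid \nu \geq \kappa_j \} = \Top_j(\psi), \qquad \{ \mu \mid \mu < \kappa_j \} = \Bot_{k-j+1}(\psi).
\]
Both classes are projective, as desired.
\end{proof}

\begin{lemma}\label{threshold lemma}
Suppose that $\LL$ has interpolation and does not recognize $\aleph_0$. Let $\lambda$ be infinite, and suppose that there is a two-cardinal sentence $\psi$ such that
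\[
(m, \lambda) \in \Pairs(\psi), \text{ for all finite } m \geq 2. \tag{$\ddagger$}
\]
Then $\LL$ recognizes an infinite cardinal $\kappa \leq \lambda$.
\end{lemma}
\begin{proof}
Using Lemma \ref{ladder lemma}, choose $\psi$ satisfying ($\ddagger$) so that the maximal length $k$ of a $\psi$-ladder is as small as possible. Since there is no ladder of length $k+1$, every member of $\Bot_1(\psi)$ is below every member of $\Top_k(\psi)$. By Lemma \ref{separation lemma}(b), $\LL$ recognizes a cardinal $\kappa \leq \min \Top_k(\psi)$ that is above all members of $\Bot_1(\psi)$. By ($\ddagger$), $\kappa$ is infinite.

Suppose that $\kappa > \lambda$. Write $\{\mu \mid \mu < \kappa\} = \Sp(\delta, U')$, where the vocabulary of $\delta$ is disjoint from that of $\psi$. Take new predicates $P$, $P'$ and $F$. Let $\psi'$ be the conjunction of $\psi^P$ and $\delta^{P'}$ with the statements that $U, V \subseteq P$, that $U' \subseteq P'$, and that $F$ is a bijection from $V$ to $U'$. Then
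\[
\Pairs(\psi') = \{ (\mu, \nu) \in \Pairs(\psi) \mid \nu < \kappa \}.
\]
So $\psi'$ is a two-cardinal sentence satisfying ($\ddagger$). But since $\kappa \leq \min \Top_k(\psi)$, there is no $\psi'$-ladder of length $k$. This contradicts the choice of $\psi$.
\end{proof}

\section{Characterization results}\label{results}

\begin{thm}\label{main}
Let $\LL$ be a logic with interpolation and let $\lambda$ be an infinite cardinal. Then $\LL$ recognizes an infinite cardinal $\kappa \leq \lambda$, or $\LL$ is first-order on the structures of size at most $\lambda$.
\end{thm}
\begin{proof}
Suppose that $\phi$ agrees with no first-order sentence on the structures of size at most $\lambda$. Replacing constants by singleton predicates, we may assume by (L4) that the vocabulary of $\phi$ is relational. If $\LL$ recognizes $\aleph_0$, then we are done, so assume that it does not.

By Lemma \ref{strategy lemma}(a) and interpolation, there is $\theta \in \LL[\sigma]$ such that
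\[
\Str_\phi \models \theta \quad \text{and} \quad \theta \models \neg \Thr.
\]
By Lemma \ref{strategy lemma}(b), $\Pi(\lambda, l) \models \theta$ for all finite $l \geq 1$. By Corollary \ref{finite cor}, for each finite $m \geq 2$ there is $l$ such that $\Pi(m, l) \models \neg\theta$. So the sentence obtained from $\theta$ by Lemma \ref{hybrid lemma} satisfies ($\ddagger$). Now apply Lemma \ref{threshold lemma}.
\end{proof}

\begin{cor}\label{threshold cor}
Let $\LL$ be a logic with interpolation.
\begin{enumerate}[{\normalfont (a)}]
\item If $\LL$ is not first-order, then it recognizes an infinite cardinal.
\item If the least infinite cardinal $\kappa$ recognized by $\LL$ is uncountable, then $\LL$ is first-order on the structures of size less than $\kappa$.
\item If $\LL$ has many-sorted interpolation and $\lambda$ is infinite, then $\LL$ is first-order on the structures of size at most $\lambda$ iff it defines no infinite cardinal $\kappa \leq \lambda$.
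\end{enumerate}
\end{cor}
\begin{proof}
(a) and (b): Let $\phi$ be an $\LL$-sentence. For each infinite $\lambda$ such that no infinite cardinal $\leq \lambda$ is recognized, Theorem \ref{main} gives a first-order sentence $\phi_\lambda$ that agrees with $\phi$ on the structures of size at most $\lambda$. These sentences agree with each other on countable structures. So they are all equivalent, by the L\"owenheim-Skolem theorem for first-order logic. Both claims follow.

(c) One direction is Theorem \ref{main}, since recognized infinite cardinals are now defined. For the other, a first-order sentence in the empty vocabulary that fails in all finite sets also fails in all infinite sets.
\end{proof}

\begin{cor}[Mundici-style]\label{countable cor}
Let $\LL$ be a logic with interpolation that is countably compact or weakly axiomatizable. Then $\LL$ is first-order on countable structures. If $\LL$ has many-sorted interpolation and is not first-order, then it defines an uncountable cardinal.
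\end{cor}
\begin{proof}
By Proposition \ref{not recognize}(a), $\LL$ does not recognize $\aleph_0$. Apply Theorem \ref{main} with $\lambda = \aleph_0$, and Corollary \ref{threshold cor}(a).
\end{proof}

So every countably compact regular logic with many-sorted interpolation that is not first-order extends the logic of an uncountable cardinality quantifier, just as the example in \cite{HS91} does.

Mekler and Shelah proved in $\mathrm{ZFC}$ that the logic $\LL(Q_\mathrm{Of})$, which adds to first-order logic quantification over isomorphisms between definable ordered fields, is compact \cite{MS93}.

\begin{cor}\label{fields cor}
No extension of $\LL(Q_\mathrm{Of})$ with interpolation is countably compact or weakly axiomatizable.
\end{cor}
\begin{proof}
$\LL(Q_\mathrm{Of})$ has a sentence saying that an ordered field has no non-trivial automorphism. It holds in the real algebraic numbers. By the Ehrenfeucht-Mostowski theorem, it fails in some countable elementarily equivalent field. So no extension of $\LL(Q_\mathrm{Of})$ is first-order on countable structures, and Corollary \ref{countable cor} applies.
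\end{proof}

\begin{cor}[Lindstr\"om-style]\label{char cor}
Let $\LL$ be a logic with interpolation. The following are equivalent:
\begin{enumerate}[{\normalfont (a)}]
\item $\LL$ is first-order.
\item Every sentence of $\LL[\{U\}]$, where $U$ is unary, is equivalent to a first-order sentence.
\item $\LL$ is compact.
\end{enumerate}
If $\LL$ has many-sorted interpolation, then these are also equivalent to each of the following:
\begin{enumerate}[{\normalfont (a)}]
\setcounter{enumi}{3}
\item Every sentence of $\LL[\varnothing]$ is equivalent to a first-order sentence.
\item Every $\LL$-sentence with an infinite model has arbitrarily large models.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (a) implies the other statements. Suppose that (a) fails. By Corollary \ref{threshold cor}(a), $\LL$ recognizes an infinite cardinal $\kappa$. Then (c) fails by Proposition \ref{not recognize}(b). By Lemma \ref{separation lemma}(a), there are $\chi \in \LL[\{U\}]$ and an infinite $\eta_0$, such that $\chi(m, \eta_0)$ is true for all finite $m$ while $\chi(\kappa, \eta_0)$ is false. No first-order sentence behaves in this way, so (b) fails.

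Under many-sorted interpolation, $\LL$ defines $\kappa$, so (d) fails. Moreover, $\LL$ can then say of a linear order that every element has fewer than $\kappa$ predecessors. This sentence has a model of size $\kappa$ and no larger model, so (e) fails.
\end{proof}

As a remark, interpolation cannot be weakened in Theorem \ref{main} to Beth's definability property, or to $\Delta$-interpolation. There is a compact proper extension of first-order logic with the Beth property \cite{She85}, and the $\Delta$-closure of a compact logic is compact \cite{MSS76}. By Proposition \ref{not recognize}(b), such logics recognize no infinite cardinal.

\end{document}
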